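\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\title{Non-existence of bounded admissible solutions\\ for the 3D Euler equation with $L^p$ vortex data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $3<p<6$ we construct a H\"older continuous velocity field of finite energy, with compactly supported vorticity in $L^p$, for which the 3D Euler equation has no bounded admissible solution on any time interval. The admissible solution is unique and conserves the energy, but the velocity itself blows up instantaneously. The data are axisymmetric without swirl, smooth except at one point, and can be taken in $C^\gamma$ for any $\gamma<1/2$ and in $H^s$ for any $s<2$. Within this symmetry class the exponent $s=2$ is sharp and blow-up is generic below it. We also identify the exact integrability exponent of the solution. The proof follows a thin vortex ring while a steady ring stretches it by an unbounded factor.
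\end{abstract}

\section{Introduction and main results}

This paper concerns the initial value problem
\begin{equation}\label{eq:IE}
\partial_tv+\Div(v\otimes v)+\nabla p=0,\qquad \Div v=0,\qquad v|_{t=0}=v^\circ,
\end{equation}
in $[0,T]\times\R^3$. We call a distributional solution $v\in L^\infty_tL^2$ \emph{admissible} if
\[
\|v(t)\|_{L^2}\leq\|v^\circ\|_{L^2}\quad\text{for a.e. }t\in[0,T].
\]
No symmetry is included in this notion. The energy inequality ties such solutions to the classical ones. If $v$ is a smooth solution with values in $H^3$, then every admissible solution $u$ obeys the weak-strong stability estimate (see \cite{Lions,DS10,BDS})
\begin{equation}\label{eq:WS}
\|u(t)-v(t)\|_{L^2}\leq\|u^\circ-v^\circ\|_{L^2}\exp\Big(\int_0^t\|\nabla v\|_{L^\infty}\Big)\quad\text{for a.e. }t.
\end{equation}

Below the Lipschitz class this estimate no longer gives uniqueness. Mengual \cite{Mengual} proved that truncated power-law vortices in the plane, which are H\"older continuous and singular at a single point, generate infinitely many bounded admissible solutions. Existence is not an issue in his setting. Indeed, a planar vorticity in $L^1\cap L^p$ with $p>2$ keeps its norm under smooth evolution, and this norm controls $\|v\|_{L^\infty}$ \cite{DM}.

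We ask whether existence survives in three dimensions. The corresponding condition is $p>3$, which again makes $v^\circ$ H\"older continuous. Such data are known to lose regularity (see Section \ref{sec:loss}), but one could still hope for a theorem of Peano type, giving at least one \emph{bounded} admissible solution for a short time. The first theorem says that there is none.

\begin{thm}\label{thm:Holder}
Let $0<\gamma<1/2$ and $p=3/(1-\gamma)\in(3,6)$. There is a divergence-free field $v^\circ\in L^2\cap C^\gamma(\R^3)$, smooth in $\R^3\setminus\{0\}$ and with compactly supported vorticity in $L^p$, such that for every $T>0$ the problem \eqref{eq:IE} has no bounded admissible solution.
\end{thm}

To explain the exponent $1/2$ we recall the structure of axisymmetric flows without swirl. These are fields $v=v_r(r,z)e_r+v_z(r,z)e_z$ in cylindrical coordinates. Their curl is $\omega e_\theta$, and the relative vorticity $\xi=\omega/r$ is transported. The conservation of the Lebesgue norms of $\xi$ gives the following fact by standard arguments (cf.~\cite{UY,JLN}; a proof is in Section \ref{sec:above}).

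\begin{prop}[Bounded solutions]\label{prop:existence}
Let $v^\circ\in L^2$ be divergence-free and axisymmetric without swirl, with compactly supported vorticity. If $\xi^\circ\in L^m(\R^3)$ for some $m>2$, there is a global admissible solution with $\|v(t)\|_{L^\infty}\leq C(1+t)$. This applies if $v^\circ\in H^s$ with $s>2$, and if $|\xi^\circ|\leq C|x|^{\gamma-2}$ with $\gamma>1/2$.
\end{prop}

The second theorem shows that the Sobolev threshold for the existence of bounded solutions in this class is exactly $s=2$. It is therefore neither the exponent $3/2$ of the embedding into $L^\infty$ nor the exponent $5/2$ of well-posedness. Let $X^s$ be the space of divergence-free axisymmetric fields without swirl in $H^s(\R^3)$.

\begin{thm}\label{thm:generic}
Let $3/2<s<2$. For every $v^\circ$ in a residual subset of $X^s$ and every $T>0$, the problem \eqref{eq:IE} has exactly one admissible solution $v$. It belongs to $C_tL^2$, conserves the energy, and satisfies
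\[
\int_0^T\|v(t)\|_{L^q(B)}\dif t=\infty
\]
for every $q>3/(2-s)$ and every open ball $B$ which meets the axis.
\end{thm}

The third theorem treats a single power-law singularity, and determines the integrability of the solution up to the endpoint.

\begin{thm}\label{thm:point}
Let $0<\gamma<1/2$ and $q_\gamma:=6/(1-2\gamma)$. There is $v^\circ\in X^{3/2+\gamma}$, smooth in $\R^3\setminus\{0\}$, with
\begin{equation}\label{eq:powerlaw}
0\leq\xi^\circ(x)\leq|x|^{\gamma-2}\,\mathbf 1_{\{|x|<1\}},
\end{equation}
such that for every $T>0$ the problem \eqref{eq:IE} has exactly one admissible solution $v$. It belongs to $C_tL^2$ and conserves the energy. For every ball $B$ centered at the origin,
\[
v\in L^\infty(0,T;L^q(B))\ \text{ if }q<q_\gamma,\qquad\quad v\notin L^1(0,T;L^q(B))\ \text{ if }q>q_\gamma.
\]
\end{thm}

The following count is behind these statements. Take a vortex ring of size $\rho$ and velocity $\rho^\gamma$. It has volume $\rho^3$ and circulation $\rho^{1+\gamma}$, and both are conserved. If the ring is stretched to radius one \emph{and its core stays round}, then its thickness becomes $\rho^{3/2}$ and its velocity $\rho^{\gamma-1/2}$. Its $L^q$ norm is $\rho^{\gamma-1/2+3/q}$, which is large exactly when $q>q_\gamma$.

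There are two obstacles. The stretching lasts $\log(1/\rho)$ turnover times of the ambient flow, which must itself solve the unforced equation. Meanwhile the core turns about $\rho^{\gamma-2}$ times, so that \eqref{eq:WS} cannot be used to compare it with an approximate solution.

Some comments on the theorems are in order.
\begin{enumerate}[(i)]
\item Theorem \ref{thm:Holder} is contained in Theorem \ref{thm:point}, because $H^{3/2+\gamma}\subset W^{1,p}\subset C^\gamma$. Letting $\gamma\to1/2$, we see that the three exponents in Proposition \ref{prop:existence} are all sharp. By rescaling time, the data can be made arbitrarily small.
\item The data may be taken above the Onsager exponent $1/3$. Weak solutions in $L_t^\infty(L^2\cap C^\beta)$ with $\beta>1/3$ conserve the energy \cite{CET,DR}. Hence our data have no weak solution at all in this class.
\item The unbounded solution is the one selected by viscosity. Any Leray solutions $v^\nu$ with datum $v^\circ$ converge to it in $L^\infty_tL^2$, and so $\|v^\nu\|_{L^1_tL^\infty}\to\infty$ as $\nu\to0$ (see Section \ref{sec:gluing}).
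\item We do not decide whether Theorem \ref{thm:Holder} holds for $1/2\leq\gamma<1$, nor the endpoint $s=2$, nor the analogous question for H\"older data in the plane.
\end{enumerate}

\section{Brief background}

\subsection{Non-uniqueness}
Convex integration was first applied to admissible solutions by De Lellis and Sz\'ekelyhidi \cite{DS10}. The examples in \cite{Mengual} placed wild data in every H\"older class below Lipschitz. Cheskidov, Zeng and Zhang \cite{CZZ} have recently found large families of such data in all dimensions. Among planar solutions with $L^p$ vorticity, non-uniqueness is due to Vishik \cite{Vishik} in the presence of a force, and to Choi \cite{HChoi}, Coiculescu \cite{Coiculescu}, and Hou, Qin, Song and Zhang \cite{HQSZ} without it. In the other direction, Galeati \cite{Galeati} showed that the planar equation is well posed for generic $L^2$ data. Our uniqueness statements rest on the same Baire argument, which combines \eqref{eq:WS} with a dense set of global smooth solutions.

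\subsection{Loss of regularity}\label{sec:loss}
The shear flows of Bardos and Titi \cite{BT} drop instantly from $C^\gamma$ to $C^{\gamma^2}$. Ill-posedness in borderline spaces was established by Bourgain and Li \cite{BL} and by Elgindi and Masmoudi \cite{EM}; see \cite{BC} for axisymmetric flows. Below the critical regularity, Luo \cite{Luo} proved norm inflation in $H^s(\R^3)$ for $0<s<5/2$. Instantaneous loss of Sobolev regularity was obtained by C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} in 2D, and by Jeong, Mart\'inez-Zoroa and O\.za\'nski \cite{JMO} in 3D. For planar H\"older data see \cite{Holder2D}.

In these theorems, as in those on finite-time singularities (e.g.~\cite{Elgindi,ABC}), the quantity shown to diverge involves derivatives of the velocity. To our knowledge, Theorem \ref{thm:Holder} is the first result which excludes all bounded admissible solutions for H\"older continuous data.

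\subsection{Vortex rings}
The closest work is the recent paper of Chen and Xie \cite{CX} on strong ill-posedness for the Navier-Stokes equation. They place a thin ring near the front pole of a smoothed Hill vortex, let it expand, and study its concentration through a logarithmic energy. This is also our basic mechanism, and we claim no priority for it. Stretching at the front pole of Hill's vortex is used in \cite{ExpGrowth} as well, to obtain exponential growth of the vorticity. The energy method for concentration goes back to Turkington \cite{Turkington} and to Benedetto, Caglioti and Marchioro \cite{BCM}; see \cite{GJZ} for a free ring over infinite times.

To start from data with positive regularity, and to reach the sharp exponents, the stretching factor must be almost the inverse of the size of the ring. Every loss has to be smaller than any fixed power of that size. We achieve this in two steps.

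First, we replace Hill's vortex by a nearby steady ring, whose stagnation point lies in irrotational fluid. Such rings go back to Norbury \cite{Norbury}, and our variational construction is in the spirit of \cite{FT,KChoi}. We prove a quantitative stability estimate for it which needs neither uniqueness nor non-degeneracy.

Second, we use a virial identity to show that the anisotropy of the thin core averages out in time. The core then keeps its optimal thickness, up to a constant, during the whole expansion. Stray vorticity is controlled by high moments, as in \cite{ISG}.

\subsection{Organization of the paper}
Section \ref{sec:axi} collects the formulas for axisymmetric flows. The steady ring, which we call the carrier, is studied in Section \ref{sec:carrier}, and the thin ring in Section \ref{sec:ring}. In Section \ref{sec:unbounded} we couple them and construct the unbounded solutions. The upper bounds are proved in Section \ref{sec:above}.

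\section{Axisymmetric flows}\label{sec:axi}

\subsection{Planar coordinates}
From now on $x=(r,z)$ and $y=(r',z')$ are points of the half-plane $\Pi=\{r>0\}$, and $\mathrm{d}x=\mathrm{d}r\,\mathrm{d}z$. The operators $\nabla$, $\nabla^\perp=(-\partial_z,\partial_r)$ and $\Div$ are the planar ones, and $\omega=\partial_zv_r-\partial_rv_z=r\xi$. The Euler equation takes either of the forms
\[
\partial_t\xi+v\cdot\nabla\xi=0,\qquad\quad\partial_t\omega+\Div(v\omega)=0.
\]
Let $\cS$ be the space of finite-energy velocities with $\xi\in C_c^\infty(\Pi)$. Every datum in $\cS$ has a global smooth solution, continuous in time with values in each $H^k(\R^3)$, which stays in $\cS$ (see \cite{UY} and \cite[Section 4.3]{MB}).

The velocity is $v=r^{-1}\nabla^\perp\psi$, where
\[
\psi(x)=\int\frac{\sqrt{rr'}}{2\pi}F(\tau)\,\omega(y)\dif y,\qquad\tau=\frac{|x-y|^2}{rr'},\qquad F(\tau)=\int_0^\pi\frac{\cos\alpha\dif\alpha}{\sqrt{2-2\cos\alpha+\tau}}.
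\]
Put $H(\tau)=-2\tau F'(\tau)$. Pairing $\alpha$ with $\pi-\alpha$ shows that $F$ and $H$ are positive. The expansions of $F$ at $0$ and $\infty$ (see \cite[Section 2]{GS}) give
\begin{equation}\label{eq:F}
H\leq CF\leq C\tau^{-3/2},\qquad\big|F-\tfrac12\log_+\tfrac1\tau\big|\leq C,\qquad|H-1|\leq C\sqrt\tau.
\end{equation}
Differentiating, we find $v(x)=\int K(x,y)\omega(y)\dif y$ with
\begin{equation}\label{eq:K}
K(x,y)=\sqrt{\frac{r'}{r}}\Big(H\,K_0(x-y)+\frac{F+H}{4\pi r}e_z\Big),\qquad K_0(w)=\frac{(w_z,-w_r)}{2\pi|w|^2}.
\end{equation}
The next lemma says that $v$ is the planar Biot-Savart field plus a bounded drift.

\begin{lemma}\label{lem:drift}
We have $|K(x,y)|\leq C|x-y|^{-1}$. If $0\leq\xi\leq\Xi$, $\Gamma=\int\omega\dif x$ and $h=(\Gamma/\Xi)^{1/3}$, then
\[
v=K_0*\omega+b,\qquad\|b\|_{L^\infty}\leq C\Gamma/h.
\]
\end{lemma}

\begin{proof}
We claim that
\[
|K(x,y)-K_0(x-y)|\leq Ck(x,y),\qquad k(x,y):=\frac{1+\log_+(r'/|x-y|)}{r'+|x-y|}\leq\frac{1}{|x-y|}.
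\]
If $|x-y|\leq r'/2$, then $|\sqrt{r'/r}\,H-1|\leq C|x-y|/r'$ and the claim follows from \eqref{eq:F}. Otherwise $r,r'\leq3|x-y|$, and $F+H\leq C\tau^{-3/2}$ gives $|K|\leq C|x-y|^{-1}\leq Ck$.

By scaling we may assume $\Xi=\Gamma=1$, so that $\omega(y)\leq r'$, and we must bound $\int k\,\omega\dif y$. The region $|x-y|\geq1$ contributes at most $1$. Where $|x-y|\leq1$ and $r'\leq2$ we have $k\omega\leq2/|x-y|$. Where $|x-y|\leq1$ and $r'\geq2$ we have $k\omega\leq\omega+\big|\log|x-y|\big|$.
\end{proof}

Since $K_0$ is odd, every $\varphi\in C^2$ satisfies
\begin{equation}\label{eq:sym}
\int\nabla\varphi\cdot v\,\omega\dif x=\int\nabla\varphi\cdot b\,\omega\dif x+\frac12\iint(\nabla\varphi(x)-\nabla\varphi(y))\cdot K_0(x-y)\,\omega(x)\omega(y)\dif x\dif y.
\end{equation}
The circulation, the impulse and the energy are
\[
\Gamma(\xi)=\int\omega\dif x,\qquad P(\xi)=\int r^2\omega\dif x,\qquad E(\xi)=\frac12\int\psi\,\omega\dif x=\frac1{4\pi}\|v\|_{L^2(\R^3)}^2.
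\]
Notice that $\int rv_r\,\omega\dif x=-\int\partial_z\psi\,\omega\dif x=0$. Hence, if $\omega$ is moved by its own velocity $v$ and by an external field $U$, that is
\begin{equation}\label{eq:external}
\partial_t\omega+\Div((v+U)\omega)=0,
\end{equation}
then
\begin{equation}\label{eq:balance}
\dot\Gamma=0,\qquad\dot P=2\int rU_r\,\omega\dif x,\qquad\dot E=\int U\cdot\nabla\psi\,\omega\dif x.
\end{equation}
A constant multiple of $e_z$ in $U$ does not contribute to \eqref{eq:balance}.

\subsection{Five-dimensional coordinates}
We also regard functions of $(r,z)$ as functions on $\R^5=\R^4\times\R$ which are radial in the first factor. Up to a constant, Lebesgue measure is then $r^3\dif x$, and $\psi=r^2\Phi$ with $\Phi=(-\Delta_{\R^5})^{-1}\xi$. Thus $P$ is the mass and $E$ the Newtonian energy of $\xi$ in $\R^5$, and
\begin{equation}\label{eq:5D}
v=(-r\partial_z\Phi,\ 2\Phi+r\partial_r\Phi).
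\end{equation}
Hill's vortex is the indicator $\xi_H$ of the unit ball. Its potential $\Phi_H$ equals $\frac16-\frac1{10}|x|^2$ inside the ball and $\frac1{15}|x|^{-3}$ outside.

We will use the following stability version of the Riesz inequality \cite[Theorem 4]{FL}. If $0\leq f\leq1$ is integrable on $\R^5$ and $B$ is a ball of volume $\|f\|_{L^1}$, then
\begin{equation}\label{eq:Riesz}
\iint_{B\times B}\frac{\dif X\dif Y}{|X-Y|^3}-\iint\frac{f(X)f(Y)}{|X-Y|^3}\dif X\dif Y\geq c\,\|f\|_{L^1}^{-3/5}\inf_{X_0\in\R^5}\|f-\mathbf 1_{B+X_0}\|_{L^1}^2.
\end{equation}

\section{The carrier}\label{sec:carrier}

\subsection{The steady ring}
For a small $\kappa>0$ we set
\[
\cH=E-\kappa\Gamma,\qquad\cH_{\max}=\sup\{\cH(\xi):0\leq\xi\leq1,\ P(\xi)=P(\xi_H)\}.
\]
The penalty $\kappa\Gamma$ will keep the vorticity away from the axis. Given $0\leq\eta\leq\kappa$, we say that $\xi$ is an \emph{$\eta$-maximizer} if $0\leq\xi\leq1$, $|P(\xi)-P(\xi_H)|\leq\eta$ and $\cH(\xi)\geq\cH_{\max}-\eta$.

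\begin{lemma}\label{lem:bathtub}
Let $\kappa$ be small and let $\xi$ be an $\eta$-maximizer, with potential $\Phi$ and velocity $v$. After a vertical translation, there are $c\in\R$ and $0\leq\xi^*\leq1$ such that, with $\Psi=r^2(\Phi-c)$ and $\omega^*=r\xi^*$:
\begin{enumerate}[(a)]
\item $\|\xi-\xi_H\|_{L^1(\R^5)}+\|\Phi-\Phi_H\|_{C^1}+|c-\frac1{15}|\to0$ as $\kappa\to0$, uniformly in $\xi$.
\item $P(\xi^*)=P(\xi)$ and $\spt\xi^*\subset\{\Psi\geq\kappa\}$. Moreover, $\{\Psi\geq\kappa/2\}\subset\{|x|\leq2,\ r^2\geq\kappa\}$.
\item $\cH(\xi^*)\geq\cH(\xi)$ and $E(\xi^*-\xi)\leq C\eta$.
\item $\int\nabla g\cdot(v-2ce_z)\,\omega^*\dif x=0$ for every $g\in C^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $E(\xi)\geq\cH(\xi_H)-\kappa\geq E(\xi_H)-C\kappa$. By \eqref{eq:Riesz}, $\xi$ is within $C\sqrt\kappa$ of the indicator of a unit ball in $L^1(\R^5)$. As $\xi$ is even in the first four variables, the center can be taken on the axis, and we translate it to the origin. Since $|\xi-\xi_H|\leq1$, the potentials are close in $C^1$.

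For each fixed $c'>0$, the volume of $\{\Phi-\kappa r^{-2}>c'\}$ in $\R^5$ tends to that of $\{\Phi_H>c'\}$ as $\kappa\to0$. Hence there is $c=\frac1{15}+o(1)$ for which the following function has $P(\xi^*)=P(\xi)$: we let $\xi^*$ be $1$ on $\{\Psi>\kappa\}$, $0$ on $\{\Psi<\kappa\}$, and a suitable constant in $[0,1]$ on $\{\Psi=\kappa\}$. This gives (a). It also gives (b), because $\Phi-c\leq\frac12$ everywhere and $\Phi<c$ for $|x|\geq2$.

Since $E$ is quadratic,
\[
\cH(\xi^*)-\cH(\xi)=\int(\Psi-\kappa)(\xi^*-\xi)\,r\dif x+E(\xi^*-\xi)\geq E(\xi^*-\xi).
\]
A dilation by a factor $1+O(\eta)$ turns $\xi^*$ into a competitor for $\cH_{\max}$. Thus $\cH(\xi^*)\leq\cH_{\max}+C\eta$, and (c) follows. Finally, $(v-2ce_z)\omega^*=\xi^*\nabla^\perp\Psi=\nabla^\perp(\Psi-\kappa)_+$ almost everywhere, which gives (d).
\end{proof}

We fix a small $\kappa$ once and for all, and let constants depend on it. By (b) and (c), there is a maximizing sequence supported in $\{|x|\leq2,\ r^2\geq\kappa\}$. On such functions $E$, $P$ and $\Gamma$ are weak-$*$ continuous, so a maximizer $\bar\xi$ exists. Lemma \ref{lem:bathtub} with $\eta=0$ gives $\bar\xi=\bar\xi^*$. We denote the associated objects by $\bar\omega,\bar v,\bar\Phi,\bar c,\bar\Psi$, and we put
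\[
W=2\bar c,\qquad\bar U=\bar v-We_z=r^{-1}\nabla^\perp\bar\Psi.
\]
By (d), $\bar\xi$ is a vortex ring which travels with speed $W$.

By (a), the function $\bar\Phi(0,\cdot)-\bar c$ has a zero $z_0$ near $1$, at which $S:=-\partial_z\bar\Phi(0,z_0)$ is close to $\frac15$. \emph{We translate $(0,z_0)$ to the origin.} The potential is harmonic near the axis, so \eqref{eq:5D} shows that $\bar U$ is smooth there and
\begin{equation}\label{eq:stagnation}
\bar U(x)=(Sr,-2Sz)+O(|x|^2),\qquad S>0.
\end{equation}
From (a) and the decay of $\bar\Phi$ we also get
\begin{equation}\label{eq:Psi}
\{\bar\Psi\geq-\kappa\}\subset\{r\leq3\},\qquad|\nabla\bar\Psi|+|x||\partial_z\bar\Psi|\leq C\quad\text{on }\{r\leq4\}.
\end{equation}
The second derivatives of $\bar\Psi$ are bounded on $\{|\bar\Psi|\leq\kappa/2\}$, which is at a positive distance from $\spt\bar\xi$.

\subsection{Stability}
Let $\bar\xi_\eta\in C^\infty_c(\Pi)$ be the radial mollification of $\bar\xi$ in $\R^5$ at a small scale $\eta$. It is a $C\eta$-maximizer, because $\bar\Phi$ and $r^{-2}$ are Lipschitz near $\spt\bar\xi$. The idea of the next proof is that a near-maximizer is nearly a travelling wave, so its shape can change only slowly.

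\begin{prop}\label{prop:stability}
Let $\omega=r\xi$, with $0\leq\xi\leq1$ and $\xi(0)=\bar\xi_\eta$, be a smooth solution of
\[
\partial_t\omega+\Div((v+e-Ve_z)\omega)=0,\qquad V(t)=\frac1{\Gamma(\xi)}\int(v+e)_z\,\omega\dif x,
\]
on $[0,t_*]$, where $v$ is the velocity of $\omega$ and $t_*\leq\eta^{-1/4}$. Suppose that $\spt\xi(t)\subset\{\bar\Psi\geq\kappa/2\}$ and that $|e|\leq\eta$ on $\spt\xi(t)$. If $\eta$ is small, then on $[0,t_*]$
\[
\|v-\bar v\|_{L^\infty}+|V-W|\leq C\eta^{1/128}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:balance}, $\xi(t)$ is a $C\eta^{3/4}$-maximizer. Take $c$ and $\xi^*$ from Lemma \ref{lem:bathtub}. The translation in that lemma is bounded, by (a) and the assumption on the support. Thus $\xi$ and $\xi^*$ are supported in a fixed compact subset of $\Pi$. For vorticities with such supports, the $L^2(\R^3)$ norm of the velocity is equivalent to the $H^{-1}(\R^2)$ norm of $\omega$. Therefore $\|\omega-\omega^*\|_{H^{-1}}\leq C\eta^{3/8}$.

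The field $v$ is bounded in $H^1\cap C^{1/2}(\R^3)$, so (d) gives
\[
\Big|\int\nabla g\cdot(v-2ce_z)\,\omega\dif x\Big|\leq C\eta^{3/8}\|\nabla g\|_{C^1}.
\]
Taking $g=z$ we get $|V-2c|\leq C\eta^{3/8}$. It follows that $\|\partial_t\omega\|_{H^{-4}}\leq C\eta^{3/8}$, and so $\|\omega-\bar\omega\|_{H^{-4}}\leq C\eta^{1/8}$. Interpolating with the bounds for $\omega$ in $L^2$ and for $v$ in $C^{1/2}$, we obtain
\[
\|v-\bar v\|_{L^2(\R^3)}\leq C\|\omega-\bar\omega\|_{H^{-1}}\leq C\eta^{1/32},\qquad\|v-\bar v\|_{L^\infty}\leq C\eta^{1/128}.
\]
Finally, (d) for $\bar\xi$ gives $\int\bar U_z\bar\omega\dif x=0$. Hence
\[
\Gamma(\xi)(V-W)=\int(v+e-\bar v)_z\,\omega\dif x+\int\bar U_z(\omega-\bar\omega)\dif x=O(\eta^{1/128}).\qedhere
\]
\end{proof}

\section{The thin ring}\label{sec:ring}

Fix $0<\gamma<1/2$ and $0<\delta<1/10$. Constants may depend on them, but not on the small parameter $\rho$. Let $\chi\in C_c^\infty(\R^2)$ be radial and supported in the unit disc, with $0\leq\chi\leq1$ and $\int\chi=1$. The initial ring is
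\begin{equation}\label{eq:ringdatum}
\xi_\rho(x)=\Xi\,\chi\Big(\frac{x-(\rho,0)}{\rho^{1+\delta}}\Big),\qquad\Xi=\rho^{\gamma-2}.
\end{equation}
The quantities in Lemma \ref{lem:drift} are
\[
\Gamma=\rho^{1+\gamma+2\delta},\qquad h=\rho^{1+2\delta/3},\qquad\Gamma/h\leq\rho^\gamma.
\]
We also set
\[
N=\log\frac1\rho,\qquad R(t)=\rho e^{St},\qquad a(t)=\Big(\frac{h^3}{R(t)}\Big)^{1/2},\qquad T_\rho=\frac{(1-\delta)N}{S}.
\]
Here $R$ is the expected radius of the ring and $a$ its expected thickness. Notice that $a(0)=\rho^{1+\delta}$ and $R(T_\rho)=\rho^\delta$.

Throughout this section $\omega=r\xi$ is a smooth, compactly supported solution of \eqref{eq:external} on $[0,T_\rho]$, with $\xi(0)=\xi_\rho$ and $0\leq\xi\leq\Xi$. We make two assumptions, in which $\beta$ is a fixed positive power of $\rho$.
\begin{enumerate}
\item[(U1)] For $x,y\in\spt\omega(t)$ we have $r\leq3$, $|U_r(x)|\leq Cr$ and $|U(x)-U(y)|\leq C|x-y|$.
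\item[(U2)] In a fixed neighborhood of the origin, $U=(Sr,-2Sz)+\tilde U$, where $\tilde U_r=0$ on the axis, $|\tilde U(0)|\leq C\beta$ and $|\nabla\tilde U(x)|\leq C(\beta+|x|)$.
\end{enumerate}

\begin{prop}\label{prop:ring}
If $\rho$ is small, then for every $t\in[0,T_\rho]$ at least half of the circulation lies in a disc of radius $C_*a(t)$ which meets $\{r\geq R(t)/4,\ |x|\leq2N^{-3}\}$. The constant $C_*$ does not depend on $\rho$ or $t$.
\end{prop}

In the proof we use the time-dependent measures
\[
\mathrm{d}\mu=\Gamma^{-1}\omega\dif x,\qquad\quad\mathrm{d}\sigma=\sqrt{r/R}\dif\mu.
\]

\subsection{The radius}

\begin{lemma}\label{lem:radius}
There is an even integer $k$ such that, with $\lambda=N^{-3}$ and $\Omega=\{(r/\lambda)^2+(z/\lambda)^k\leq1\}$,
\[
\mu(\Omega^c)+\sigma(\Omega^c)\leq C\rho^\delta,\qquad\int\frac rR\dif\mu\leq1+CN^{-2},\qquad\sigma(\Pi)\leq1+CN^{-2}.
\]
\end{lemma}

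\begin{proof}
Let $k\geq4$ be even, $\varphi_0=(r/\lambda)^2+(z/\lambda)^k$ and $\varphi=\Theta(\varphi_0)$. Here $\Theta$ is smooth, concave and non-decreasing, equal to the identity on $[0,1]$ and constant on $[2,\infty)$. We estimate $Y=\int\varphi\dif\mu$.

On $\{\varphi_0\leq2\}$, (U2) gives $|\tilde U_r|\leq C\lambda r$ and $|\tilde U_z|\leq C(\beta+r^2+z^2)$. Using the term $-2Sz$ and Young's inequality to absorb $\beta$, we get
\[
U\cdot\nabla\varphi_0\leq(2S+C_k\lambda)\varphi_0+C_k(\beta/\lambda)^k.
\]
Since $u\Theta'(u)\leq\Theta(u)$, the same inequality holds everywhere for $\varphi$.

The self-induced velocity preserves the impulse, so in $\int\nabla\varphi\cdot v\dif\mu$ we may replace $\varphi$ by $\tilde\varphi=\varphi-(r/\lambda)^2$. For $r,r'\leq3$ we have
\[
|\nabla\tilde\varphi|\leq\frac{C_k}{\lambda^2}\varphi^{1-2/k},\qquad\frac{|\nabla\tilde\varphi(x)-\nabla\tilde\varphi(y)|}{|x-y|}\leq\frac{C_k}{\lambda^2}\big(\varphi(x)^{1-2/k}+\varphi(y)^{1-2/k}\big).
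\]
Indeed, $\tilde\varphi=(z/\lambda)^k$ in $\Omega$, while $\varphi\geq1$ outside $\Omega$ and $|\nabla^2\tilde\varphi|\leq C_k\lambda^{-2}$ everywhere. By \eqref{eq:sym}, Lemma \ref{lem:drift}, and the inequalities of Jensen and Young,
\[
\Big|\int\nabla\varphi\cdot v\dif\mu\Big|\leq C_k\lambda^{-2}\rho^\gamma Y^{1-2/k}\leq\lambda Y+C_k(\lambda^{-3}\rho^\gamma)^{k/2}.
\]
We fix $k$ so large that $\dot Y\leq(2S+C\lambda)Y+\rho^3$ for small $\rho$. Since $Y(0)\leq(1+C\rho^\delta)(\rho/\lambda)^2$ and $\lambda T_\rho\leq CN^{-2}$, we obtain $Y\leq(1+CN^{-2})(R/\lambda)^2$. Hence
\[
\int_\Omega r^2\dif\mu\leq(1+CN^{-2})R^2,\qquad\mu(\Omega^c)\leq CN^6R^2.
\]
The lemma follows from the Cauchy-Schwarz inequality, $r\leq3$ and $R\leq\rho^\delta$.
\end{proof}

\subsection{The energy}
We normalize the energy and compare it with that of a round core:
\[
\cE=\frac{4\pi E}{\Gamma^2R}=\iint F\dif\sigma\dif\sigma,\qquad\quad\cD=\log\frac Ra-\cE+C_0.
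\]
The constant $C_0$ is chosen in the next lemma, which shows that the deficit $\cD$ controls the size of the core.

\begin{lemma}\label{lem:concentration}
For a suitable $C_0$ we have $\cD\geq1$ and $\cD(0)\leq C$. If $a<\ell\leq R$ and $\theta=\cD/\log(\ell/a)$, there is a disc $B$ of radius $\ell$ with
\begin{equation}\label{eq:disc}
|\sigma(B)-1|+\mu(B^c)+\mu(\{r\leq R/4\})\leq C\theta.
\end{equation}
\end{lemma}

\begin{proof}
Let $a\leq\ell\leq R$. By \eqref{eq:F},
\[
F\leq C+\log_+\frac{\sqrt{rr'}}R+\log\frac R\ell+\mathbf 1_{\{|x-y|\leq\ell\}}\log\frac\ell a+\log_+\frac a{|x-y|}.
\]
Since $\int\log(1+r/R)\dif\sigma\leq\int(r/R)\dif\mu\leq2$, the second term has a bounded integral against $\sigma\otimes\sigma$. So does the last one. Indeed, on the disc $\{y:|x-y|\leq a\}$ the density of $\sigma$ is at most $Ma^{-2}$ with $M=(1+r/R)^{3/2}$, and therefore
\[
\int\log_+\frac a{|x-y|}\dif\sigma(y)\leq\log M+\int\log_+\frac a{\sqrt M|x-y|}\dif\sigma(y)\leq\log M+C.
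\]
Let $m_\ell=\sigma\otimes\sigma(\{|x-y|\leq\ell\})$. As $\sigma(\Pi)\leq1+CN^{-2}$ and $\log(R/a)\leq CN$, we get $\cE\leq\log(R/\ell)+m_\ell\log(\ell/a)+C$. For a suitable $C_0$ this reads
\[
(1-m_\ell)\log(\ell/a)\leq\cD-1.
\]
The choice $\ell=a$ gives $\cD\geq1$. At $t=0$ we have $\sigma(\Pi)=1+O(\rho^\delta)$ and $F\geq\log(R/a)-C$ on the support, so $\cD(0)\leq C$.

For $\ell>a$ we have $m_\ell\geq1-\theta$ and $\theta\geq1/(CN)$. Hence some disc $B$ of radius $\ell$ has $\sigma(B)\geq1-C\theta$, and then $\sigma(B^c)\leq C\theta$. Moreover,
\[
\int\big(\sqrt{r/R}-1\big)^2\dif\mu=\int\frac rR\dif\mu-2\sigma(\Pi)+1\leq C\theta,
\]
which bounds $\mu(\{r\leq R/4\})$. On $\{r\geq R/4\}$ we have $\mu\leq2\sigma$, and \eqref{eq:disc} follows.
\end{proof}

Next we compute the work done by the strain. Let $\vartheta$ be the angle between $x-y$ and $e_r$.

\begin{lemma}\label{lem:work}
We have $\dot\cE=3S\iint H\sin^2\vartheta\dif\sigma\dif\sigma+O(N^{-2})$.
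\end{lemma}

\begin{proof}
By \eqref{eq:balance}, $\dot E$ is obtained by differentiating the kernel $\sqrt{rr'}F(\tau)$ along $(U(x),U(y))$. The logarithmic derivatives of $\sqrt{rr'}$ and of $|x-y|$ in this direction are
\[
A_1=\frac12\Big(\frac{U_r(x)}r+\frac{U_r(y)}{r'}\Big),\qquad A_2=\frac{(U(x)-U(y))\cdot(x-y)}{|x-y|^2}.
\]
Since $\dot R=SR$, we find
\[
\dot\cE=\iint\big((A_1-S)F+(A_1-A_2)H\big)\dif\sigma\dif\sigma.
\]
For the field $(Sr,-2Sz)$ one has $A_1=S$ and $A_2=S-3S\sin^2\vartheta$, which gives the main term. The remainder is at most $C\lambda F$ on $\Omega\times\Omega$ by (U2), and at most $CF$ elsewhere by (U1).

On the support, $F\leq C+\log_+(1/|x-y|)$. The measure $\sigma$ has mass at most $2$ and density at most $\rho^{-C}$, so $\int F\dif\sigma(y)\leq CN$. The total error is thus at most $CN(\lambda+\sigma(\Omega^c))\leq CN^{-2}$.
\end{proof}

\subsection{The shape of the core}
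For a round core the average of $\sin^2\vartheta$ is $\frac12$. In that case $\cE$ grows at the rate $\frac32S$, exactly like $\log(R/a)$. We cannot show that the core is round at each time. However, its anisotropy
\[
\mathcal A=\iint\cos2\vartheta\dif\mu\dif\mu
\]
is almost a time derivative. To see this we work at the scale $\ell=\rho^{1+5\delta/6}$, for which
\begin{equation}\label{eq:scales}
\frac a\ell+\frac\ell h+\frac\ell R+\frac{\ell^2}\Gamma\leq C\rho^{\delta/6}.
\end{equation}
Let $B$ be the corresponding disc in Lemma \ref{lem:concentration}. The right-hand side of \eqref{eq:disc} is at most $C\cD/N$.

\begin{lemma}\label{lem:virial}
For $t\leq T_\rho$ we have $\big|\int_0^t\mathcal A\big|\leq C+\frac CN\int_0^t\cD$.
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth even function with $\phi(w)=w_rw_z$ for $|w|\leq2\ell$, $\phi=0$ for $|w|\geq3\ell$, and $|\nabla^j\phi|\leq C\ell^{2-j}$ for $j\leq2$. Put $\mathcal V=\iint\phi(x-y)\dif\mu\dif\mu$, so that $|\mathcal V|\leq C\ell^2$.

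We differentiate $\mathcal V$ using the decomposition $U+b+K_0*\omega$ of the transporting field. By (U1), the contribution of $U$ is $O(\ell^2)$. By Lemma \ref{lem:drift}, that of $b$ is $O(\ell\Gamma/h)$. Symmetrizing the last term and using \eqref{eq:scales},
\[
\frac{\dot{\mathcal V}}\Gamma=\iiint\big(\nabla\phi(x-x')-\nabla\phi(y-x')\big)\cdot K_0(x-y)\dif\mu(x)\dif\mu(y)\dif\mu(x')+O(\rho^{\delta/6}).
\]
The integrand is bounded. When the three points lie in $B$ it equals, with $w=x-y$,
\[
\frac{w_z^2-w_r^2}{2\pi|w|^2}=-\frac{\cos2\vartheta}{2\pi}.
\]
Therefore $\mathcal A=-2\pi\dot{\mathcal V}/\Gamma+O(\cD/N)$. We integrate in time and use $|\mathcal V|\leq C\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ring}]
We first check that
\begin{equation}\label{eq:lower}
\iint H\sin^2\vartheta\dif\sigma\dif\sigma\geq\frac{1-\mathcal A}2-\frac{C\cD}N.
\end{equation}
The left-hand side is non-negative, so we may assume that $\cD/N$ is small. Then $B$ meets $\{r\geq R/4\}$. On $B$, the density $\mathrm{d}\sigma/\mathrm{d}\mu$ varies by a factor $1+O(\ell/R)$, and its average is $\sigma(B)/\mu(B)=1+O(\cD/N)$. Also $H=1+O(\ell/R)$ on $B\times B$. Discarding the complement of $B\times B$ and using $\mu(B^c)\leq C\cD/N$, we obtain \eqref{eq:lower}.

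By Lemma \ref{lem:work} and \eqref{eq:lower},
\[
\dot\cD=\tfrac32S-\dot\cE\leq\tfrac32S\mathcal A+C\cD/N.
\]
Lemma \ref{lem:virial} then gives $\cD(t)\leq C+\frac CN\int_0^t\cD$. Since $T_\rho\leq CN$, Gr\"onwall's inequality shows that $\cD\leq C$ on $[0,T_\rho]$.

Finally we apply Lemma \ref{lem:concentration} at the scale $C_*a$, with $C_*$ so large that the right-hand side of \eqref{eq:disc} is at most $\frac14$. Since $\mu(\Omega^c)$ is small, the resulting disc meets $\Omega\cap\{r\geq R/4\}$.
\end{proof}

\section{Unbounded solutions}\label{sec:unbounded}

\subsection{The coupling}
We now insert a small copy of the carrier and the ring into an arbitrary smooth flow.

\begin{prop}\label{prop:inflation}
Let $0<\gamma<1/2$, $q_\gamma<q<\infty$, $u^\circ\in\cS$ and $\varepsilon>0$. Let $B_\varepsilon\subset\R^3$ be the ball of radius $\varepsilon$ around a point $x_0$ of the axis. There is $w\in\cS$, with relative vorticity $\xi_w$, such that
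\[
\|w\|_{H^{3/2+\gamma}}<\varepsilon,\qquad0\leq\xi_w\leq|x-x_0|^{\gamma-2}\,\mathbf 1_{B_\varepsilon},
\]
and the solution $u$ with datum $u^\circ+w$ satisfies $\int_0^\varepsilon\|u(t)\|_{L^q(B_\varepsilon)}\dif t>1/\varepsilon$.
\end{prop}

\begin{proof}
We may assume $x_0=0$. Since $q>q_\gamma$, we can fix $0<\delta<1/10$ with
\begin{equation}\label{eq:delta}
\gamma-\tfrac12+\tfrac3q+4\delta<0.
\end{equation}
We set $L=\rho^\delta$, $\eta=L^{1/8}$ and $\beta=\eta^{1/128}$, and we let $\rho\to0$. Constants may depend on $u^\circ$.

\emph{Step 1. The datum.} Let $\tilde w$ be the velocity of $\bar\xi_\eta+\xi_\rho$, and let $w(x)=L^{3/4}\tilde w(x/L)$. Write $s=\frac32+\gamma$.

The curl associated with $\xi_\rho$ has norm $O(\rho^{\gamma+1/2+\delta})$ in $L^2(\R^3)$ and $O(\rho^{\gamma-1/2})$ in $H^1(\R^3)$. By interpolation it is bounded in $H^{s-1}$. The curl associated with $\bar\xi_\eta$ is $O(\eta^{-1})$ in $H^1$. Both are supported in a fixed ball, so
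\[
\|w\|_{H^s}\leq CL^{9/4-s}\eta^{-1}\leq CL^{1/8}.
\]
Moreover $\bar\xi_\eta+\xi_\rho\leq C|x|^{\gamma-2}$, which gives $0\leq\xi_w\leq CL^{3/4-\gamma}|x|^{\gamma-2}\mathbf 1_{\{|x|\leq CL\}}$. Thus $w$ has the required size for small $\rho$.

\emph{Step 2. The moving frame.} The rescaled field $v(t,x)=L^{-3/4}u(L^{1/4}t,Lx)$ solves the Euler equation. We split its relative vorticity into three transported parts $\xi_0+\xi_1+\xi_2$, with velocities $v_0,v_1,v_2$. The first comes from $u^\circ$, while $\xi_1(0)=\bar\xi_\eta$ and $\xi_2(0)=\xi_\rho$. Define
\[
Z(0)=0,\qquad\dot Z=\frac1{\Gamma(\xi_1)}\int v_z\,\omega_1\dif x,
\]
and replace $z$ by $z+Z(t)$ in the argument of all these functions. The particles then move with velocity $v_2+U$, where $U=v_0+v_1-\dot Ze_z$.

Fix a compact neighborhood $Q\subset\Pi$ of the support of the vorticity of $u^\circ$. Let $[0,t_*]\subset[0,T_\rho]$ be the maximal interval on which the following hold:
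\begin{enumerate}
\item[(B0)] in the original variables, $\spt\xi_0\subset Q$;
\item[(B1)] $\spt\xi_1\subset\{\bar\Psi\geq\frac45\kappa\}$;
\item[(B2)] $\spt\xi_2\subset\{|\bar\Psi|\leq\frac35\kappa\}$.
\end{enumerate}
By (B0), the field $v_0$ is harmonic in a cylinder of radius comparable to $1/L$. After rescaling this gives $|v_0|\leq CL^{-3/4}$ everywhere and $|\nabla v_0|\leq CL^{1/4}$ on $\{r\leq4\}$.

The sets in (B1) and (B2) are at a fixed positive distance, so $|v_2|\leq C\Gamma$ on $\spt\xi_1$. Here $\Gamma=\Gamma(\xi_\rho)\leq\rho$. Hence Proposition \ref{prop:stability} applies to $\xi_1$, with $e=v_0-v_0(t,0)+v_2$ and $Ve_z=\dot Ze_z-v_0(t,0)$. It yields
\begin{equation}\label{eq:U}
U=\bar U+(v_0-v_0(t,0))+(v_1-\bar v)+(W-V)e_z,\qquad\|v_1-\bar v\|_{L^\infty}+|V-W|\leq C\beta.
\end{equation}
Since $\bar U\cdot\nabla\bar\Psi=0$ and the radial part of $v_0$ vanishes on the axis, \eqref{eq:Psi} and \eqref{eq:U} imply
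\begin{equation}\label{eq:tangent}
|U\cdot\nabla\bar\Psi|\leq C\beta\quad\text{on }\{\bar\Psi\geq-\kappa\}.
\end{equation}

\emph{Step 3. We show that $t_*=T_\rho$.} It suffices to improve the three conditions strictly.

On $\spt\xi_0$ the original velocity $u$ is bounded by a constant, and the original time is at most $CL^{1/4}N\to0$. This improves (B0).

Initially $\bar\Psi\geq\kappa-C\eta$ on $\spt\xi_1$. By \eqref{eq:tangent}, $\bar\Psi$ changes by at most $C\beta N$ along the trajectories of these particles. This improves (B1).

For (B2) we first control the circulation of the stray particles. Let $0\leq g\leq1$ be a smooth function of $\bar\Psi$, equal to $0$ where $|\bar\Psi|\leq\kappa/10$ and to $1$ where $|\bar\Psi|\geq\kappa/5$. It is bounded in $C^2(\Pi)$, so for $j\geq3$
\[
|\nabla g^j(x)-\nabla g^j(y)|\leq C_j|x-y|\big(g(x)^{j-2}+g(y)^{j-2}\big).
\]
Let $Y=\Gamma^{-1}\int g^j\omega_2\dif x$. By \eqref{eq:sym}, Lemma \ref{lem:drift} and \eqref{eq:tangent},
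\[
Y(0)=0,\qquad\dot Y\leq C_j(\beta+\rho^\gamma)Y^{1-2/j}.
\]
Thus $Y\leq(C_jN(\beta+\rho^\gamma))^{j/2}\leq\rho^{10}$, for $j$ large and $\rho$ small.

The part of $\omega_2$ in $\{|\bar\Psi|\geq\kappa/5\}$ therefore has integral at most $\rho^{10}$, and it is bounded by $3\Xi$. By the kernel bound in Lemma \ref{lem:drift}, its velocity is at most $C(\Xi\rho^{10})^{1/2}\leq C\Gamma$. It follows that $|v_2|\leq C\Gamma$ on $\{\frac25\kappa\leq|\bar\Psi|\leq\frac35\kappa\}$. In this region $\bar\Psi$ changes along trajectories at a rate $O(\beta)$. Hence no particle of $\spt\xi_2$ reaches $|\bar\Psi|=\kappa/2$, which improves (B2).

\emph{Step 4. Conclusion.} The set in (B2) lies in $\{r\leq3\}$, contains the axis, and is at a fixed distance from $\spt\xi_1$. Therefore (U1) holds for $\omega_2$. Near the origin $v_1-\bar v$ is harmonic in $\R^3$, so its gradient is $O(\beta)$. Thus (U2) follows from \eqref{eq:stagnation} and \eqref{eq:U}.

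Let $t\in[T_\rho-1,T_\rho]$, so that $R\simeq\rho^\delta$ and $a\simeq\rho^{(3+\delta)/2}$. Let $D$ be the disc given by Proposition \ref{prop:ring}. The concentric disc $2D$ lies in $\{r\geq R/5,\ |x|\leq3N^{-3}\}$, where $\xi_0=\xi_1=0$. By Stokes' theorem, $\oint|v|\geq\Gamma/2$ on every concentric circle between $\partial D$ and $\partial(2D)$. Hence $\int_{2D}|v|\dif x\geq c\,\Gamma a$, and H\"older's inequality gives
\[
\Big(\int_{2D}|v|^q\,r\dif x\Big)^{1/q}\geq c\,\frac\Gamma a(Ra^2)^{1/q}\geq c\,\rho^{\gamma-\frac12+\frac3q+2\delta}.
\]
We return to the original variables. Both the time $L^{1/4}T_\rho$ and the displacement $L|Z|\leq CL^{1/4}N$ tend to zero. Therefore
\[
\int_0^\varepsilon\|u(t)\|_{L^q(B_\varepsilon)}\dif t\geq c\,L^{1+3/q}\rho^{\gamma-\frac12+\frac3q+2\delta}\geq c\,\rho^{\gamma-\frac12+\frac3q+4\delta},
\]
which tends to infinity by \eqref{eq:delta}.
\end{proof}

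\subsection{The gluing}\label{sec:gluing}
Fix $0<\gamma<1/2$ and a point $x_0$ of the axis. For $n\geq2$ let
\[
J_n(u)=\int_0^{1/n}\|u(t)\|_{L^{q_\gamma+1/n}(B_{1/n}(x_0))}\dif t.
\]
By Fatou's lemma, $J_n$ is lower semicontinuous on $L^\infty_tL^2$.

Suppose that $u^\circ\in\cS$ has a solution $u$ with $J_n(u)>n$. By \eqref{eq:WS}, there is an open ball in $L^2$ around $u^\circ$, of radius at most
\[
\frac1n\exp\Big(-\int_0^n\|\nabla u\|_{L^\infty}\dif t\Big),
\]
such that $J_n>n$ for every admissible solution on $[0,1/n]$ whose datum lies in that ball. We call it an \emph{$n$-ball at $x_0$}. Admissible solutions with data in it stay within $1/n$ of $u$ in $L^2$ up to time $n$.

\begin{lemma}\label{lem:balls}
Suppose that $v^\circ$ belongs to an $n$-ball at $x_0$ for every $n\geq2$. Then for every $T>0$ there is exactly one admissible solution $v$. It is the limit in $C_tL^2$ of the solutions issued from the centers of the balls, and it conserves the energy. Moreover, $v\notin L^1(0,T;L^q(B))$ for every $q>q_\gamma$ and every open ball $B\ni x_0$.
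\end{lemma}

\begin{proof}
Let $u_n^\circ$ be the centers, which converge to $v^\circ$ in $L^2$. For fixed $n$ and all large $m$, $u_m^\circ$ lies in the $n$-th ball, so $\|u_m-u_n\|_{C([0,n];L^2)}\leq1/n$. Thus $u_n$ converges in $C([0,T];L^2)$ for every $T$. The limit $v$ is a weak solution with constant energy.

Any admissible solution with datum $v^\circ$ is within $1/n$ of $u_n$ for all $n\geq T$, and so it equals $v$. Finally $J_n(v)>n$ for all $n$, and for large $n$ the quantity $J_n(v)$ is at most the norm of $v$ in $L^1(0,T;L^q(B))$.
\end{proof}

For a Leray solution $v^\nu$ with datum $v^\circ$, the comparison \eqref{eq:WS} with $u_n$ holds with an additional term $C_n\sqrt\nu$. Letting $\nu\to0$ and then $n\to\infty$ gives comment (iii) of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $\gamma=s-\frac32$, so that $q_\gamma=3/(2-s)$. The space $\cS$ is dense in $X^s$. Indeed, by truncating in frequency and then cutting off the vector potential, we reduce to smooth compactly supported fields. For these, cutting off $\xi$ in $\{r\leq\varepsilon\}$ changes the velocity by $O(\varepsilon)$ in $H^2$.

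By Proposition \ref{prop:inflation}, for each $n$ and $x_0$ the union of all $n$-balls at $x_0$ meets $X^s$ in an open dense set. We intersect these sets over $n$ and over the rational points $x_0$ of the axis, and we apply Lemma \ref{lem:balls}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Let $u_1^\circ=0$. For $n\geq2$ we apply Proposition \ref{prop:inflation} at the origin, with $q=q_\gamma+1/n$ and $\varepsilon=\varepsilon_n$, to define $u_n^\circ=u_{n-1}^\circ+w_n$. We take $\varepsilon_n\leq2^{-n}$, so that $u_n^\circ$ is the center of an $n$-ball. We also require $\varepsilon_n$ to be smaller than $2^{-n}$ times the radius of each previous ball, and smaller than the distance from the origin to the support of the vorticity of $u_{n-1}^\circ$.

Then $v^\circ=\sum w_n$ converges in $H^{3/2+\gamma}$ and belongs to all the balls. The vorticities of the $w_n$ have disjoint supports which shrink to the origin. Hence \eqref{eq:powerlaw} holds for $v^\circ$ and for every $u_n^\circ$, and $v^\circ$ is smooth away from the origin. Lemma \ref{lem:balls} gives all the assertions except the bound for $q<q_\gamma$, which is proved in the next section.
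\end{proof}

\section{The cases $\gamma>1/2$ and $q<q_\gamma$}\label{sec:above}

Both upper bounds come from the fact that an axisymmetric velocity obeys the planar Sobolev inequalities. For a solution with values in $\cS$, Lemma \ref{lem:drift} and the transport of $\xi$ give, for all $A>0$ and $m\geq1$,
\begin{equation}\label{eq:apriori}
|v|\leq\frac C{|\cdot|}*|\omega|,\qquad\|\omega\|_{L^1(\Pi)}\leq\|\xi^\circ\|_{L^1(\R^3)},\qquad\|\omega\|_{L^m(\Pi\cap\{r\leq A\})}\leq A^{1-\frac1m}\|\xi^\circ\|_{L^m(\R^3)},
\end{equation}
where the convolution is planar.

\begin{proof}[End of the proof of Theorem \ref{thm:point}]
By \eqref{eq:powerlaw}, the relative vorticities of the $u_n^\circ$ are bounded in $L^1\cap L^m$ for $1<m<3/(2-\gamma)$. This last exponent is less than $2$. By \eqref{eq:apriori} and the planar Hardy-Littlewood-Sobolev inequality, the $u_n$ are bounded in $L^\infty_tL^q_{\mathrm{loc}}$ with $q=2m/(2-m)$, and so is their limit. As $m\to3/(2-\gamma)$, this exponent tends to $6/(1-2\gamma)=q_\gamma$.
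\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:existence}]
We may assume $m<\infty$. We approximate $\xi^\circ$ in $L^m$ by functions in $C_c^\infty(\Pi)$ with uniformly bounded supports; their velocities converge in $L^2$. For the corresponding solutions, let $A(t)$ be the maximum of $r$ on $\spt\omega(t)$. With $\theta=\frac m{2(m-1)}<1$, \eqref{eq:apriori} gives
\[
\|v\|_{L^\infty}\leq C\|\omega\|_{L^1(\Pi)}^{1-\theta}\|\omega\|_{L^m(\Pi)}^\theta\leq CA^{1/2}.
\]
Since $\dot A\leq\|v\|_{L^\infty}$, we get $\|v(t)\|_{L^\infty}\leq C(1+t)$, uniformly along the approximation. The solutions are then bounded in $H^1$ on bounded time intervals. By the Aubin-Lions lemma, a subsequence converges in $C_tL^2_{\mathrm{loc}}$ to a weak solution with the same bound. It is admissible by lower semicontinuity of the energy.

If $v^\circ\in H^s$ with $s>2$, then $|\xi^\circ|\leq C|\nabla^2v^\circ|\in L^m$ for some $m>2$. If $\gamma>1/2$, then $|x|^{\gamma-2}\in L^m_{\mathrm{loc}}$ for some $m>2$.
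\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster, M.~P.~Coiculescu. Finite-time singularity formation for the three-dimensional Euler equations. arXiv:2611.26772.

\bibitem{BC} J.~Bang, A.~Cheskidov. Sharp ill-posedness of the Euler equations in Lorentz spaces. arXiv:2605.16502.

\bibitem{BT} C.~Bardos, E.~S.~Titi. Loss of smoothness and energy conserving rough weak solutions for the 3d Euler equations. \emph{Discrete Contin. Dyn. Syst. Ser. S} 3 (2010).

\bibitem{BCM} D.~Benedetto, E.~Caglioti, C.~Marchioro. On the motion of a vortex ring with a sharply concentrated vorticity. \emph{Math. Methods Appl. Sci.} 23 (2000).

\bibitem{BL} J.~Bourgain, D.~Li. Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces. \emph{Invent. Math.} 201 (2015).

\bibitem{BDS} Y.~Brenier, C.~De Lellis, L.~Sz\'ekelyhidi Jr. Weak-strong uniqueness for measure-valued solutions. \emph{Comm. Math. Phys.} 305 (2011).

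\bibitem{CX} Q.~Chen, Y.~Xie. Vortex ring expansion mechanism for strong ill-posedness of the Navier--Stokes equations. arXiv:2612.03927.

\bibitem{CZZ} A.~Cheskidov, Z.~Zeng, D.~Zhang. Admissible solutions of the Euler equations. arXiv:2610.22491.

\bibitem{HChoi} H.~Choi. Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653.

\bibitem{KChoi} K.~Choi. Stability of Hill's spherical vortex. \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{Coiculescu} M.~P.~Coiculescu. Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655, arXiv:2611.10211.

\bibitem{CET} P.~Constantin, W.~E, E.~S.~Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165 (1994).

\bibitem{CMO} D.~C\'ordoba, L.~Mart\'inez-Zoroa, W.~O\.za\'nski. Instantaneous gap loss of Sobolev regularity for the 2D incompressible Euler equations. arXiv:2210.17458.

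\bibitem{DS10} C.~De Lellis, L.~Sz\'ekelyhidi Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195 (2010).

\bibitem{DM} R.~J.~DiPerna, A.~J.~Majda. Concentrations in regularizations for 2-D incompressible flow. \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem{DR} J.~Duchon, R.~Robert. Inertial energy dissipation for weak solutions of incompressible Euler and Navier-Stokes equations. \emph{Nonlinearity} 13 (2000).

\bibitem{Elgindi} T.~M.~Elgindi. Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$. \emph{Ann. of Math.} 194 (2021).

\bibitem{EM} T.~M.~Elgindi, N.~Masmoudi. $L^\infty$ ill-posedness for a class of equations arising in hydrodynamics. \emph{Arch. Ration. Mech. Anal.} 235 (2020).

\bibitem{FL} R.~L.~Frank, E.~H.~Lieb. Proof of spherical flocking based on quantitative rearrangement inequalities. arXiv:1909.04595.

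\bibitem{FT} A.~Friedman, B.~Turkington. Vortex rings: existence and asymptotic estimates. \emph{Trans. Amer. Math. Soc.} 268 (1981).

\bibitem{Galeati} L.~Galeati. The 2D Euler equations are well-posed for generic initial data in $L^2$. arXiv:2604.14100.

\bibitem{GS} T.~Gallay, V.~\v{S}ver\'ak. Remarks on the Cauchy problem for the axisymmetric Navier-Stokes equations. arXiv:1510.01036.

\bibitem{GJZ} D.~Guo, I.-J.~Jeong, L.~Zhao. Global dynamics of a single vortex ring. arXiv:2602.20131.

\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song, W.~Zhang. Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553.

\bibitem{ISG} D.~Iftimie, T.~C.~Sideris, P.~Gamblin. On the evolution of compactly supported planar vorticity. \emph{Comm. Partial Differential Equations} 24 (1999).

\bibitem{JMO} I.-J.~Jeong, L.~Mart\'inez-Zoroa, W.~S.~O\.za\'nski. Instantaneous continuous loss of Sobolev regularity for the 3D incompressible Euler equation. arXiv:2508.06333.

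\bibitem{JLN} Q.~Jiu, J.~Liu, D.~Niu. Global existence of weak solutions to the 3D incompressible axisymmetric Euler equations without swirl. arXiv:1605.06740.

\bibitem{Lions} P.-L.~Lions. \emph{Mathematical Topics in Fluid Mechanics, Vol.~1}. Oxford University Press, 1996.

\bibitem{Luo} X.~Luo. Illposedness of incompressible fluids in supercritical Sobolev spaces. arXiv:2404.07813.

\bibitem{MB} A.~J.~Majda, A.~L.~Bertozzi. \emph{Vorticity and Incompressible Flow}. Cambridge University Press, 2002.

\bibitem{Mengual} F.~Mengual. Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data. arXiv:2304.09578.

\bibitem{Norbury} J.~Norbury. A steady vortex ring close to Hill's spherical vortex. \emph{Proc. Cambridge Philos. Soc.} 72 (1972).

\bibitem{Turkington} B.~Turkington. On the evolution of a concentrated vortex in an ideal fluid. \emph{Arch. Ration. Mech. Anal.} 97 (1987).

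\bibitem{UY} M.~R.~Ukhovskii, V.~I.~Yudovich. Axially symmetric flows of ideal and viscous fluids filling the whole space. \emph{J. Appl. Math. Mech.} 32 (1968).

\bibitem{Vishik} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. arXiv:1805.09426, arXiv:1805.09440.

\bibitem{ExpGrowth} Exponential growth of the vorticity maximum in axisymmetric Euler flows without swirl. Preprint, arXiv:2612.31209.

\bibitem{Holder2D} Instantaneous loss of global H\"older regularity for the two-dimensional Euler equations. Preprint, arXiv:2612.46522.

\end{thebibliography}

\end{document}
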